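\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{{\varepsilon}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\KK{{\mathcal K}}
\newcommand\HH{{\mathcal H}}
\newcommand\DD{{\mathcal D}}
\newcommand\dd{{\mathsf d}}
\newcommand\mm{{\mathsf m}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[From Vlasov-Poisson to the quasilinear equations]{Derivation of the quasilinear equations from the Vlasov-Poisson system in a weakly diffusive regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a beam of electrons of small density $\eta$ which crosses a cold plasma in one dimension. The dynamics is given by the nonlinear Vlasov-Poisson system, with a spatial diffusion of strength $\eps$ acting on the beam. We prove that when $\eta$ and $\eps$ go to $0$ and the box becomes large, at suitable polynomial rates, the velocity distribution and the spectrum of the electric field converge to the solution of the self-consistent quasilinear equations. The convergence holds on time intervals of length $T/\eta$ for every $T$. It therefore covers the growth of the waves, their saturation and the formation of a plateau.
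\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute beam of electrons which crosses a plasma is unstable. It amplifies the Langmuir waves whose phase velocity lies where its velocity distribution is increasing. These waves scatter the electrons, flatten the distribution and finally stop growing. The standard description of this process is the quasilinear theory of Vedenov, Velikhov and Sagdeev~\cite{VVS} and of Drummond and Pines~\cite{DP}. For a one-dimensional cold plasma with plasma frequency $1$, it reads
\begin{equation}\label{eq:QL}
\partial_\tau F=\partial_v(D\,\partial_vF),\qquad \partial_\tau D=\pi v^2D\,\partial_vF .
\end{equation}
Here $F(\tau,v)$ is the velocity distribution of the beam. The diffusion coefficient $D$ is related to the spectral density $I(\tau,k)$ of the electric field by
\begin{equation}\label{eq:DI}
D(\tau,v)=\frac\pi v\,I\Big(\tau,\frac1v\Big),\qquad v>0 .
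\end{equation}
The second equation in~\eqref{eq:QL} is Landau's formula for the growth rate of a wave, evaluated on the current distribution.

The derivation of~\eqref{eq:QL} from the Vlasov-Poisson system is an old problem, see Bardos and Besse~\cite{BB}. The difficulty is that the field is not given. It is produced by the particles that it scatters, and it has to be followed over a very large number of plasma periods. The formal derivation also relies on a loss of memory of the phases of the particles, whose origin is debated~\cite{ALP,BEEB}. In this paper the loss of memory comes from a small diffusion in position, which leaves no trace in the limit. In that setting we derive the full system~\eqref{eq:QL}, for arbitrarily long quasilinear times.

\subsection{The model}
The position $x$ belongs to $\T_L:=\R/L\Z$, the velocity $v$ to $\R$, and $\la\cdot\ra$ denotes the average over $\T_L$. The ions form a fixed neutralizing background. The beam has distribution $\eta f(t,x,v)$, and $\rho:=\int f\,dv$ has average $1$. The other electrons are cold. The one with label $y$ is located at $y+\xi(t,y)$, and their density is $n$. The equations are
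\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\partial_tf+v\,\partial_xf+E\,\partial_vf=\eps\,\partial_x^2f,\\
&\partial_t^2\xi=E(t,y+\xi),\qquad n(t,y+\xi)\,(1+\partial_y\xi)=1,\\
&\partial_xE=n-1+\eta(\rho-1),\qquad \la E\ra=0 .
\end{aligned}
\right.
\end{equation}
For $\eps=0$ this is the Vlasov-Poisson system for the sum of $\eta f$ and a monokinetic distribution. Neither population is linearized.

We fix once and for all a number $V>0$, a probability density $F^\circ\in C_c^\infty((0,V))$ and a function
\begin{equation}\label{eq:D0}
D^\circ(v)=v^q(V-v)^q\,b(v)\quad\text{on }[0,V],\qquad D^\circ=0\quad\text{elsewhere},
\end{equation}
where $q\ge10$ is an integer and $b\in C^\infty([0,V])$ is positive. Neither $F^\circ$ nor $D^\circ$ has to be small. Let $I^\circ$ be associated to $D^\circ$ by~\eqref{eq:DI}, and let $\Lambda:=\frac{2\pi}L\Z\setminus\{0\}$. The initial state is a homogeneous beam together with waves of spectrum $I^\circ$:
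\begin{equation}\label{eq:data}
f(0)=F^\circ,\qquad (\xi+i\partial_t\xi)(0,y)=-2\sqrt\eta\sum_{k\in\Lambda,\,k>0}a_k^\circ e^{iky},\qquad 2|a_k^\circ|^2=\frac{2\pi}LI^\circ(k).
\end{equation}
The phases of the $a_k^\circ$ are arbitrary.

\subsection{Main results and known results}
\subsubsection*{Main results and comments}
We write $\|g\|^2:=\la\int|g|^2dv\ra$, and $E_k:=\la Ee^{-ikx}\ra$ for the Fourier coefficients of the field.

\begin{theo}\label{theo:main}
The system~\eqref{eq:QL} has a global solution $(F,D)$ with data $(F^\circ,D^\circ)$. As $\tau\to\infty$, $F(\tau)$ converges in $L^2$ to a profile $F_\infty$ which is nonincreasing on $(0,V)$.

For every $T>0$ there are $\eps_0>0$ and $C>0$ with the following property. If $0<\eps\le\eps_0$ and
\begin{equation}\label{eq:scaling}
\eps^{-2}\le L\le\eps^{7/2}\,\eta^{-1/2},
\end{equation}
then the solution of~\eqref{eq:main} with data~\eqref{eq:data} exists on $[0,T/\eta]$, and for all $t$ in this interval
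$$
\|f(t)-F(\eta t)\|\le C\eps^{3/4},\qquad
\sum_{k\in\Lambda,\,k>0}\Big|\frac2\eta|E_k(t)|^2-\frac{2\pi}LI(\eta t,k)\Big|\le C\eps^{1/4}.
$$
\end{theo}

\begin{rem}
The profile $F_\infty$ is the plateau distribution given explicitly in Theorem~\ref{theo:QL}. Since $T$ is arbitrary, along any family of parameters satisfying~\eqref{eq:scaling} we have
$$
\lim_{\tau\to\infty}\ \limsup_{\eps\to0}\ \|f(\tau/\eta)-F_\infty\|=0 .
$$
\end{rem}

\begin{rem}
Condition~\eqref{eq:scaling} allows $\eps=\eta^{1/11}$. It also allows $L=\eta^{-2/5}$ with $\eps=\eta^{1/35}$. A single wave traps the particles in a range of velocities of width $(\eta/L)^{1/4}$, while neighboring phase velocities differ by about $1/L$. In the second example the ratio $(\eta L^3)^{1/4}$ of these two quantities goes to infinity, so the theorem includes regimes of strongly overlapping resonances.
\end{rem}

\begin{rem}
We do not treat $\eps=0$, which remains open. The diffusion acts only on the beam, and it models a decorrelation of phases rather than Coulomb collisions. We do not expect the exponents in~\eqref{eq:scaling} to be optimal. The natural limit of a perturbative argument is $\eps\sim\eta^{1/3}$, the rate at which the waves themselves decorrelate the orbits~\cite{Dup}.
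\end{rem}

\subsubsection*{Strategy of the proof}
One linear estimate, Lemma~\ref{lem:Penrose}, follows an observation of Tristani~\cite{Tri}. A weak collision operator preserves the closed Volterra equation satisfied by each mode of the density, and only changes its kernel. Moreover, the Fourier transform in time of the new kernel is within $O(\eps)$ of the collisionless one, uniformly in the mode. In~\cite{Tri} this keeps the Penrose function away from zero and gives linear Landau damping. In our problem the Penrose function has zeros close to the plasma frequency. The same comparison shows that the growth rates and the diffusion coefficient at positive $\eps$ are those of~\eqref{eq:QL} up to $O(\eps)$.

The main task is to control the nonlinear dynamics during a time $T/\eta$, while the kernel changes by an amount of order one. A direct Gronwall argument would lose a factor $\exp(\eps^{-C})$. We proceed in three steps. First, energy and entropy give a priori bounds on the whole time interval. Here we use Dawson's observation~\cite{Daw} that cold plasma oscillations are linear in Lagrangian variables. Second, we write the beam equation in a dual form, in which these bounds are enough to control all nonlinear terms. Third, we compare the solution with $(F,D)$ by a modulated energy, in the spirit of Yau~\cite{Yau} and Brenier~\cite{Bre}. The dissipation due to $\eps\partial_x^2$ dominates the quasilinear dissipation with the exact constant. This lets us complete a square and obtain a Gronwall constant independent of $\eps$, without estimating any velocity derivative of $f$.

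\subsubsection*{State of the art}
Diffusion in velocity has been derived in several settings where the force is a \emph{prescribed} random field. We mention Kesten and Papanicolaou~\cite{KP}, Poupaud and Vasseur~\cite{PV}, and Elskens and Pardoux~\cite{EP}. The closest work to ours is that of Bardos and Besse~\cite{BB}. For a prescribed stochastic field, they obtain diffusion matrices related to those of the quasilinear and resonance broadening theories. For the deterministic self-consistent problem, they show that compactness in time of the field forces the limiting diffusion to vanish. None of these results yields the second equation in~\eqref{eq:QL}. To our knowledge, Theorem~\ref{theo:main} is the first derivation of the coupled system on its own time scale.

The reduction of~\eqref{eq:QL} to a scalar equation and the plateau are classical in physics~\cite{VVS,IR}, and weak solutions were constructed by Huang and Gamba~\cite{HG}. We include a proof of what we need about~\eqref{eq:QL} because we use precise information at the edges of the spectrum.

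In the stable case, nonlinear Landau damping is due to Mouhot and Villani~\cite{MV}. After~\cite{Tri}, it was proved uniformly in a weak collision frequency by Bedrossian~\cite{Bed}, by Chaturvedi, Luk and Nguyen~\cite{CLN}, and by Bedrossian, Zhao and Zi~\cite{BZZ}. In these works the field decays, whereas here it grows and persists. Finally, adding a weak noise to a Hamiltonian dynamics in order to derive a macroscopic equation is a known device. See Olla, Varadhan and Yau~\cite{OVY} for the Euler equations, and Duerinckx and Le Bihan~\cite{DLB} for a model of Lenard-Balescu thermalization.

\subsection{Notations and tools}
\subsubsection*{Fourier transform and norms}
For a function of $x$ we set $g_k:=\la ge^{-ikx}\ra$ and $\|g\|^2:=\la|g|^2\ra$. For a function of $v$, $\|g\|$ is the norm of $L^2(\R)$ and $\widehat g(s):=\int ge^{-isv}dv$. For families indexed by $k$ we also take the $\ell^2$ norm in $k$. We write $z^*$ for the complex conjugate, $F':=\partial_vF$, and
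$$
\bar f:=\la f\ra,\qquad h:=f-\bar f,\qquad\tau:=\eta t .
$$
We shall often use that a periodic function with zero average satisfies $\|g\|_\infty\le L\la|\partial_xg|\ra$.

\subsubsection*{Two standard facts}
The first one follows from the Krylov-Safonov and Schauder estimates, see~\cite{Lie}.

\begin{lem}\label{lem:par}
Let $w$ be a classical solution of $\partial_sw=A(x)\,w\,\partial_x^2w+B(x)\,w$ in a cylinder, with $A$ and $B$ smooth and with $A$ and $w$ valued in $[1/M,M]$. Then on any smaller cylinder with the same final time, each derivative of $w$ is bounded in terms of $M$, the two cylinders and finitely many derivatives of $A$ and $B$. The same holds up to the parabolic boundary for smooth compatible initial and Dirichlet data. In particular, the Dirichlet problem has a smooth solution as long as $w$ stays between two positive constants.
\end{lem}

The second one is the local theory of~\eqref{eq:main} for fixed parameters. The usual iteration gives a unique maximal solution such that $\xi$, $\partial_t\xi$ and $f$ are continuous in time with values in $H^3$, and $f$ has bounded support in $v$. It satisfies $0\le f\le\|F^\circ\|_\infty$. It can be continued as long as $|\partial_y\xi|\le1/2$. Indeed $|E|\le2L$, so the support grows at most linearly. Hence $\rho$ and $\partial_xE$ are bounded on bounded time intervals, and the higher norms satisfy linear Gronwall inequalities.

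\subsubsection*{Notation}
The positive constants $C$ and $c$ depend only on $F^\circ$, $D^\circ$, $T$ and the orders of the derivatives involved. They never depend on $\eta$, $\eps$, $L$ or the phases in~\eqref{eq:data}.

\subsection{Outline of the paper}
Section~\ref{sec:QL} is about the limit system~\eqref{eq:QL}, and Section~\ref{sec:VP} is about the convergence of~\eqref{eq:main}. Theorem~\ref{theo:main} is the combination of Theorems~\ref{theo:QL} and~\ref{theo:VP}.

\section{The quasilinear equations}\label{sec:QL}

On $(0,V)$ we set
$$
w:=\frac D{\pi v^2},\qquad w^\circ:=\frac{D^\circ}{\pi v^2},\qquad G(v):=\int_0^vF^\circ-w^\circ(v).
$$
The two equations in~\eqref{eq:QL} give $\partial_\tau F=\partial_v\partial_\tau w$. So the system is equivalent to
\begin{equation}\label{eq:w}
\partial_\tau w=\pi v^2\,w\,F',\qquad F=F^\circ+\partial_v(w-w^\circ),
\end{equation}
which is a degenerate parabolic equation for $w$.

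\begin{theo}\label{theo:QL}
The system~\eqref{eq:QL} has a solution with data $(F^\circ,D^\circ)$ such that $F\in C^\infty([0,\infty)\times\R)$ is a probability density supported in $[0,V]$ and $D=D^\circ\exp(\pi v^2\int_0^\tau F')$. It conserves the energy $\frac12\int v^2F\,dv+\int_0^\infty I\,dk$. For all integers $i,j,M\ge0$ and all $T>0$,
\begin{equation}\label{eq:flat}
|\partial_\tau^i\partial_v^jF|\le C_M\,D^M\quad\text{on }[0,T]\times[0,V].
\end{equation}
Moreover, if $G_\infty$ is the least concave majorant of $G$ on $[0,V]$, then
\begin{equation}\label{eq:plateau}
F(\tau)\to F_\infty:=\partial_vG_\infty\ \text{ in }L^2(0,V),\qquad w(\tau)\to G_\infty-G\ \text{ uniformly}.
\end{equation}
\end{theo}

Thus $F_\infty$ is constant on each interval where waves survive. When $D^\circ$ is small, this is the usual equal area construction.

\subsection{The truncated problem}
Let $\kappa>0$ be so small that $\operatorname{supp}F^\circ\subset(\kappa,V-\kappa)$. We consider~\eqref{eq:w} on $[\kappa,V-\kappa]$, with $w=w^\circ$ at the endpoints and at $\tau=0$.

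\begin{lem}\label{lem:barrier}
The truncated problem has a global smooth solution. There is $\lambda>0$, independent of $\kappa$, such that
\begin{equation}\label{eq:barrier}
e^{-\lambda\tau}w^\circ\le w\le e^{\lambda\tau}w^\circ,\qquad w\le w^\circ+1,\qquad F\ge0 .
\end{equation}
\end{lem}

\noindent{\it Proof of Lemma~\ref{lem:barrier}.}
The data are compatible to all orders, because $F^\circ$ vanishes near the endpoints. By Lemma~\ref{lem:par} it is enough to prove~\eqref{eq:barrier} a priori. The function $F$ solves $\partial_\tau F=\partial_v(DF')$ with $F'=0$ at the endpoints. Hence $F\ge0$ and $\int F=1$. Since $w-w^\circ=\int_\kappa^v(F-F^\circ)$, we get $w\le w^\circ+1$ everywhere, and $w\le w^\circ$ for $v\ge v_1:=\max\operatorname{supp}F^\circ$.

Suppose that at some time $w/w^\circ$ has a maximum $\phi>1$. It is attained at an interior point $v\le v_1$, where $\partial_v^2w\le\phi\,\partial_v^2w^\circ$. By~\eqref{eq:D0} we have $v^2|\partial_v^2w^\circ|\le Cw^\circ$ on $(0,v_1]$. So at this point
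$$
\partial_\tau\log w=\pi v^2F'\le\pi v^2\big((\phi-1)|\partial_v^2w^\circ|+|\partial_vF^\circ|\big)\le C(w+1)\le C .
$$
At a minimum $\phi\in(0,1)$ we have $\partial_v^2w\ge\phi\,\partial_v^2w^\circ$, and therefore
$$
\partial_\tau\log w\ge-\pi V^2\big(|\partial_v^2w^\circ|+|\partial_vF^\circ|\big)\ge-C .
$$
These two inequalities give the first bound in~\eqref{eq:barrier}. \qed

\subsection{Proof of Theorem~\ref{theo:QL}}
By Lemmas~\ref{lem:par} and~\ref{lem:barrier}, a subsequence converges as $\kappa\to0$ to a smooth solution of~\eqref{eq:w} on $[0,\infty)\times(0,V)$ which satisfies~\eqref{eq:barrier}. We first study it near the endpoints, and then for large times.

\smallskip
\noindent{\it Proof of the estimate~\eqref{eq:flat}.}
Let $v_0\in(0,V)$ be at a small distance $d$ from $\{0,V\}$, and let $\mu:=D^\circ(v_0)/d^2\le Cd^{q-2}$. For $|x|<1/2$ and $0\le s\le\mu T$, we set
$$
W(s,x):=\frac{w(s/\mu,v_0+dx)}{w^\circ(v_0)},\qquad W^\circ:=W(0,\cdot).
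$$
Since $F^\circ$ vanishes near the endpoints,
$$
\partial_sW=(1+dx/v_0)^2\,W\,\partial_x^2(W-W^\circ).
$$
The function $W^\circ$ is a stationary solution, so we can extend $W$ by $W^\circ$ for $s<0$. Uniformly in $v_0$, the derivatives of $W^\circ$ are bounded, and $W$ lies between two positive constants by~\eqref{eq:barrier}. Lemma~\ref{lem:par} then bounds all derivatives of $W$ for $|x|\le1/4$ and $s\le\mu T$, uniformly in $v_0$.

As $W-W^\circ$ vanishes for $s\le0$, Taylor's formula shows that its derivatives are $O(\mu^M)$ for every $M$. So all derivatives of $w-w^\circ$ vanish to infinite order at $0$ and $V$, and $F$ extended by zero is smooth and has mass $1$. Together with $D\ge cD^\circ$, this gives~\eqref{eq:flat}. Finally $I\,dk=vw\,dv$, so the derivative of the energy is $-\int vDF'+\int vDF'=0$. \qed

\smallskip
\noindent{\it Proof of the convergence~\eqref{eq:plateau}.}
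Let $\mathcal A:=\{\omega\in H^1_0(0,V):\omega\ge0\}$ and $F_\omega:=\partial_v(G+\omega)$. Then $w(\tau)\in\mathcal A$ and $F=F_w$. For $\omega\in\mathcal A\cap C_c^\infty((0,V))$,
$$
\frac d{d\tau}\int_0^V\frac{w-\omega\log w}{\pi v^2}\,dv=\int(w-\omega)F'=-\int(F-F_\omega)F\le\frac12\|F_\omega\|^2-\frac12\|F\|^2 .
$$
The integral on the left is bounded from below because $w$ is bounded, and $\|F(\tau)\|$ is nonincreasing. Hence $\lim\|F(\tau)\|\le\|F_\omega\|$. By density this holds for all $\omega\in\mathcal A$.

So $w(\tau)$ is a minimizing family for $\|F_\omega\|$ on the closed convex set $\mathcal A$, and it converges in $H^1_0$ to the minimizer $\omega_\infty$. The optimality conditions say that $G+\omega_\infty$ is concave, and affine on each component of $\{\omega_\infty>0\}$. This means that $G+\omega_\infty=G_\infty$. \qed

\section{The weakly diffusive Vlasov-Poisson system}\label{sec:VP}

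We fix $T$, assume~\eqref{eq:scaling} with $\eps$ small, and set
\begin{equation}\label{eq:delta}
\delta:=\sqrt\eta\,L\le\eps^{7/2}.
\end{equation}
We split $E=E_c+\eta E_b$, where $\partial_xE_c=n-1$, $\partial_xE_b=\rho-1$, and both fields have zero average. Since $\partial_y[E_c(y+\xi)]=-\partial_y\xi$, we find $E_c(y+\xi)=-\zeta$, where $\zeta:=\xi-\la\xi\ra$.

We translate the variable $x$ by $\la\xi\ra(t)$, which changes none of the quantities in Theorem~\ref{theo:main}. With $U(t):=\la\partial_t\xi\ra$ and $X:=y+\zeta$, the system becomes
\begin{equation}\label{eq:moving}
\left\{
\begin{aligned}
&\partial_tf+(v-U)\partial_xf+E\,\partial_vf=\eps\,\partial_x^2f,\\
&\partial_t^2\zeta+\zeta=\eta\big(E_b\circ X-\la E_b\circ X\ra\big),\qquad E_c\circ X=-\zeta .
\end{aligned}
\right.
\end{equation}
Let $k_0:=1/(2V)$, let $\KK:=\{k\in\Lambda:k\ge k_0\}$, and let $\Pi$ be the projection on the modes $|k|<k_0$. We define the wave field, the amplitudes and the intensities by
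$$
E^w:=-\zeta+\eta\,\Pi E_b,\qquad a_k:=\frac{e^{it}}{2\sqrt\eta}\big(E^w_k-i\partial_t\zeta_k\big),\qquad N_k:=2|a_k|^2,\qquad k\in\Lambda .
$$
Then
\begin{equation}\label{eq:Ew}
E^w_k=\sqrt\eta\,\big(a_ke^{-it}+a_{-k}^*e^{it}\big),\qquad\|E^w\|^2+\|\partial_t\zeta\|^2=2\eta\sum_{k\in\Lambda}N_k .
\end{equation}
The quasilinear intensities are $I_k:=\frac{2\pi}LI(\tau,k)$ for $k>0$, and $I_k:=0$ for $k<0$. They vanish for $k\le1/V$, and $N_k=I_k$ at $t=0$. From now on $F$, $D$ and $I_k$ are evaluated at $\tau=\eta t$.

\begin{theo}\label{theo:VP}
The solution exists on $[0,T/\eta]$, and on this interval
\begin{equation}\label{eq:finalf}
\|f-F\|^2+\sum_{k\in\KK}\big(\sqrt{N_k}-\sqrt{I_k}\big)^2\le C\eps^{3/2}
\end{equation}
and
\begin{equation}\label{eq:finalE}
\sum_{k\in\Lambda,\,k>0}\Big|\frac2\eta|E_k|^2-I_k\Big|\le C\eps^{1/4}.
\end{equation}
\end{theo}

\subsection{The Penrose function}
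Let us freeze $\tau$ and linearize the beam equation around $F$. Up to the contribution of the initial datum, one finds $E_{b,k}(t)=\int_0^tK_\eps(t-s,k)E_k(s)\,ds$, where
$$
K_\eps(t,k):=-t\,e^{-\eps k^2t}\,\widehat F(kt),\qquad\widetilde{K_\eps}(\omega,k):=\int_0^\infty K_\eps(t,k)\,e^{i\omega t}\,dt .
$$
The Penrose function of the whole plasma is $1-\omega^{-2}-\eta\widetilde{K_\eps}(\omega,k)$. Its zero near $\omega=1$ is approximately $1+\frac\eta2\widetilde{K_\eps}(1,k)$. This explains the role of $\gamma_k^\eps:=\im\widetilde{K_\eps}(1,k)$, which is the growth rate of $N_k$ in the time $\tau$.

We shall work with the symbols
$$
z_k(v):=\eps k^2+i(kv-1),\qquad \ell_k:=\frac{\eps k^2}{|z_k|^2},\qquad m_k:=\frac{kv-1}{|z_k|^2},\qquad\text{so that}\quad\frac1{z_k^*}=\ell_k+im_k .
$$
For $k>0$ we have $\ell_k(v)=\frac\pi kP_{\eps k}(v-1/k)$, where $P_r(x)=\frac1\pi\frac r{r^2+x^2}$ is the Poisson kernel. Hence, for $k\in\KK$ and $j\le2$,
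\begin{equation}\label{eq:symbols}
\ell_k\le\frac C\eps,\qquad\int\ell_k\,dv\le C,\qquad|\partial_v^j\ell_k|\le\frac{C\ell_k}{\eps^j},\qquad\|\partial_v^j\ell_k\|+\|\partial_v^jm_k\|\le\frac C{\eps^{j+1/2}} .
\end{equation}
Writing $1/z_k=\int_0^\infty e^{-z_kt}dt$, we find $\int F'/z_k\,dv=-ik\widetilde{K_\eps}(1,k)$. So for $k>0$,
$$
\gamma_k^\eps=\frac1k\int\ell_kF'\,dv,\qquad\gamma_k^0=\frac\pi{k^2}F'(1/k),\qquad\text{and}\qquad\partial_\tau I_k=\gamma_k^0I_k .
$$

\begin{lem}\label{lem:Penrose}
Let $D_I:=\sum_{k\in\KK}I_k\ell_k$. For $\tau\le T$,
$$
\sup_{k\in\KK}|\gamma_k^\eps-\gamma_k^0|\le C\eps,\qquad\sup_{v\in\R}|D_I-D|\le C\eps .
$$
\end{lem}

\noindent{\it Proof of Lemma~\ref{lem:Penrose}.}
We compare the two kernels as in~\cite{Tri}. Since $1-e^{-\eps k^2t}\le\eps k^2t$,
$$
|\widetilde{K_\eps}(1,k)-\widetilde{K_0}(1,k)|\le\eps k^2\int_0^\infty t^2|\widehat F(kt)|\,dt\le\frac{C\eps}k ,
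$$
which is the first bound.

For fixed $v$, the function $k\mapsto\ell_k(v)$ is rational of bounded degree, and it is at most $C/\eps$ for $k\ge k_0$. So the total variation of $k\mapsto I(\tau,k)\ell_k(v)$ is at most $C/\eps$. Up to an error $C/(\eps L)\le C\eps$, the Riemann sum $D_I(v)$ is therefore equal to
$$
\int_0^\infty I(\tau,k)\,\ell_k(v)\,dk=\int_0^VD(u)\,P_{\eps/u}(v-u)\,du .
$$
The difference between this integral and $D(v)$ is
$$
\frac1{2\pi}\int_\R e^{isv}\Big(\int_0^VD(u)\big(e^{-\eps|s|/u}-1\big)e^{-isu}\,du\Big)ds .
$$
We have $|\partial_u^j(e^{-\eps|s|/u}-1)|\le C\eps|s|u^{-j-1}$, and $D$ vanishes to order $q$ at $0$ and $V$. After three integrations by parts, the inner integral is at most $C\eps|s|(1+|s|)^{-3}$. This is integrable in $s$ and gives the second bound. \qed

\subsection{A priori estimates}
We introduce
$$
\dd(t):=\Big\la\int\frac{|\partial_xf|^2}f\,dv\Big\ra^{1/2},\qquad\mm(t):=\eta+\delta\,\dd(t),\qquad R:=E-E^w .
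$$

\begin{lem}\label{lem:apriori}
The solution exists on $[0,T/\eta]$. On this interval,
\begin{gather}
\int\dd^2\,dt\le\frac C\eps,\qquad\int\dd\,dt\le\frac C{\sqrt{\eta\eps}},\label{eq:ap1}\\
\|\partial_xf\|\le C\dd,\qquad\|h\|_{L^2_vL^\infty_x}+\|\rho-1\|_\infty\le CL\dd,\label{eq:ap2}\\
\|E\|+|U|\le C\sqrt\eta,\qquad\|a\|\le C,\qquad\|\partial_ta\|\le C\mm,\label{eq:ap3}\\
\|R\|\le C\sqrt\eta\,\delta\eps^{-1/2},\qquad\la|R|\ra\le C\eta\,(\eps^{-1/2}+L\dd).\label{eq:ap4}
\end{gather}
For $k\in\KK$ we have
\begin{equation}\label{eq:ap5}
\partial_ta_k=-\frac{\sqrt\eta}{2k}\,e^{it}\rho_k+r_k,\qquad\text{with}\quad\int\|r\|\,dt\le C\delta\eps^{-1/2}.
\end{equation}
Finally,
\begin{equation}\label{eq:ap6}
\frac12\int v^2\bar f\,dv+\sum_{k\in\Lambda}N_k\le\frac12\int v^2F\,dv+\sum_{k\in\KK}I_k+C\eps^{1/2}.
\end{equation}
\end{lem}

\noindent{\it Proof of Lemma~\ref{lem:apriori}.}
The total energy
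$$
\HH:=\frac\eta2\int v^2\bar f\,dv+\frac12\big(U^2+\|\partial_t\zeta\|^2+\|E\|^2\big)
$$
satisfies $\frac{d}{dt}\HH=\eta\eps\la E\,\partial_x\rho\ra$. Initially $\HH\le C\eta$ and $\|\partial_y^2\zeta\|+\|\partial_t\partial_y^2\zeta\|\le C\sqrt\eta$, so that $\|\partial_y\zeta\|_\infty\le C\delta$. Let $[0,t_*]\subset[0,T/\eta]$ be the largest interval on which
\begin{equation}\label{eq:boot1}
\HH\le\HH(0)+\eta,\qquad\|\partial_y\zeta\|_\infty\le1/2 .
\end{equation}
On this interval $\int v^2\bar f\le C$ and $\|E\|+|U|+\|\partial_t\zeta\|\le C\sqrt\eta$. Since $\|E_b\|_\infty\le L$ and $\eta L\le\sqrt\eta$, we also have $\|\zeta\|\le C\|E_c\|\le C\sqrt\eta$, and hence $\|a\|\le C$.

The entropy $\la\int f\log f\,dv\ra$ decreases at the rate $\eps\dd^2$. It is bounded from below, because $f\log f\ge-v^2f-e^{-v^2}$. This gives~\eqref{eq:ap1}. Let $\mathsf j:=\int vf\,dv$. The bound on $f$ and the Cauchy-Schwarz inequality give
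$$
\|\partial_xf\|+\la|\partial_x\rho|\ra+\la|\partial_x\mathsf j|\ra\le C\dd .
$$
We deduce~\eqref{eq:ap2} and $\|\mathsf j-\la\mathsf j\ra\|_\infty\le CL\dd$. Moreover $\|\partial_x\rho\|\le\|\rho\|_\infty^{1/2}\dd\le\dd+CL\dd^2$, so by~\eqref{eq:ap1} and~\eqref{eq:delta},
\begin{equation}\label{eq:drho}
\int\|\partial_x\rho\|\,dt\le\frac C{\sqrt{\eta\eps}},\qquad\text{and hence}\qquad\HH\le\HH(0)+C\eta\,\eps^{1/2}.
\end{equation}
Next we differentiate the equation for $\zeta$ twice in $y$:
$$
(\partial_t^2+1)\,\partial_y^2\zeta=\eta\,(\partial_x\rho)\circ X\,(1+\partial_y\zeta)^2+\eta\,(\rho-1)\circ X\;\partial_y^2\zeta .
$$
We have $\eta\int\|\rho-1\|_\infty dt\le C\delta\eps^{-1/2}\le C$. So~\eqref{eq:drho} and Gronwall's lemma give
\begin{equation}\label{eq:zeta}
\|\partial_y\zeta\|+\|\partial_y^2\zeta\|\le C\sqrt{\eta/\eps},\qquad\|\partial_y\zeta\|_\infty\le C\delta\eps^{-1/2}.
\end{equation}
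For small $\eps$, the bounds~\eqref{eq:drho} and~\eqref{eq:zeta} strictly improve~\eqref{eq:boot1}. Therefore $t_*=T/\eta$.

To estimate $R=(E_c+\zeta)+\eta(1-\Pi)E_b$, we write
$$
(E_c+\zeta)\circ X=\zeta\circ X-\zeta=\zeta\int_0^1\partial_y\zeta(y+s\zeta)\,ds .
$$
The Jacobians of the maps $y\mapsto y+s\zeta$ lie in $[1/2,3/2]$. So $E_c+\zeta$ is at most $C\|\zeta\|\|\partial_y\zeta\|_\infty$ in $L^2$, and at most $C\|\zeta\|\|\partial_y\zeta\|$ in $L^1$. On the other hand, $\|(1-\Pi)E_b\|\le\min(L,CL\dd)$. This proves~\eqref{eq:ap4}.

The amplitudes satisfy
$$
\partial_ta_k=\frac{\sqrt\eta}2\,e^{it}\Big(-i(E_b\circ X-E_b)-i(1-\Pi)E_b+\Pi\,\partial_tE_b\Big)_k ,
$$
where $\partial_tE_b=\la\mathsf j\ra-\mathsf j+U(\rho-1)+\eps\partial_x\rho$. We have $\|E_b\circ X-E_b\|\le\|\rho-1\|_\infty\|\zeta\|\le C\sqrt\eta L\dd$. The other two terms in the parentheses have norm at most $CL\dd$. This completes~\eqref{eq:ap3}. It also gives~\eqref{eq:ap5}, since $E_{b,k}=\rho_k/(ik)$.

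Finally, by~\eqref{eq:Ew} and~\eqref{eq:ap4},
$$
\frac\HH\eta=\frac12\int v^2\bar f\,dv+\sum_{k\in\Lambda}N_k+\frac{U^2}{2\eta}+O(\delta\eps^{-1/2}).
$$
Now $U(0)=0$, the quasilinear energy is conserved, and $\sum I_k=\int I\,dk+O(1/L)$. So~\eqref{eq:ap6} follows from~\eqref{eq:drho}. \qed

\subsection{The beam equation in dual form}
The symbol $1/z_k$ is the transform, at the plasma frequency, of the propagator which defines $K_\eps$. Instead of solving for $f_k$ with this propagator, we apply it to test functions.

We call a family $(\psi_k(t,v))_{k\in\Lambda}$ \emph{admissible} on a time interval if $\beta_k:=\psi_ka_k$ is absolutely continuous in $t$ and
\begin{equation}\label{eq:adm}
\|\partial_v^j\beta\|\le C\eps^{-j-1/2}\quad(j\le2),\qquad\|\partial_v^j\partial_t\beta\|\le C\eps^{-j-1}\mm\quad(j\le1).
\end{equation}
The sign $\iint$ stands for integration over $v\in\R$ and over the slow time in $[0,\tau]$, where $\tau\le T$.

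\begin{lem}\label{lem:dual}
If $\psi$ is admissible on $[0,\tau/\eta]$, then
$$
\iint\frac2{\sqrt\eta}\sum_{k\in\Lambda}\re\big(z_k\,\psi_k^*a_k^*e^{it}f_k\big)=\iint\bar f\,\sum_{k\in\Lambda}N_k\,\partial_v\re\psi_k+O(\eps^{3/2}).
$$
\end{lem}

\noindent{\it Proof of Lemma~\ref{lem:dual}.}
By truncation we may assume that only finitely many $\psi_k$ are nonzero. Let $\Psi:=2\sqrt\eta\re\sum\beta_ke^{i(kx-t)}$, and let $\Psi^\sharp$ be the same sum with $\partial_t\beta_k$ in place of $\beta_k$. Both have zero average in $x$. The operator $\partial_t+v\partial_x+\eps\partial_x^2$ multiplies $e^{i(kx-t)}$ by $-z_k^*$. Testing~\eqref{eq:moving} against $\Psi$, we obtain
\begin{multline*}
2\sqrt\eta\int\sum_k\re\big(z_k\beta_k^*e^{it}f_k\big)\,dv=\int\la E^w\partial_v\Psi\ra\bar f\,dv-\frac d{dt}\int\la\Psi f\ra\,dv\\
+\int\Big(\la\Psi^\sharp h\ra+U\la\Psi\,\partial_xf\ra+\la E\,\partial_v\Psi\,h\ra+\la R\,\partial_v\Psi\ra\bar f\Big)dv .
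\end{multline*}
We integrate in $t$ over $[0,\tau/\eta]$. The left side becomes the left side of the statement. We show that each of the last five terms contributes $O(\delta\eps^{-2})$, which is $O(\eps^{3/2})$ by~\eqref{eq:delta}.

The time derivative gives at most $C\sqrt\eta\,\eps^{-1/2}$. By~\eqref{eq:adm} and Lemma~\ref{lem:apriori}, the four remaining terms are bounded respectively by
\begin{align*}
&C\sqrt\eta\,\eps^{-1}\int\mm\,L\dd\,dt\le C\delta\eps^{-1}\big(\sqrt{\eta/\eps}+\delta/\eps\big),\\
&C\eta\,\eps^{-1/2}\int\dd\,dt\le C\sqrt\eta\,\eps^{-1},\\
&C\eta\,\eps^{-3/2}\int L\dd\,dt\le C\delta\eps^{-2},\\
&C\sqrt\eta\,\eps^{-3/2}\int\|R\|\,dt\le C\delta\eps^{-2}.
\end{align*}

There remains the first term. By~\eqref{eq:Ew},
$$
\int\la E^w\partial_v\Psi\ra\bar f\,dv=\eta\int\bar f\sum_kN_k\,\partial_v\re\psi_k\,dv+2\eta\re\big(e^{-2it}Z\big),\qquad Z:=\sum_ka_{-k}\int\partial_v\beta_k\,\bar f\,dv .
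$$
The first part is the main term of the statement. For the second one, $|Z|\le C\eps^{-3/2}$. Moreover $\partial_t\bar f=-\partial_v\la Eh\ra$, and $\|\la Eh\ra\|\le C\sqrt\eta L\dd\le C\mm$. Integrating by parts in $v$ in the corresponding term, we get $|\partial_tZ|\le C\eps^{-5/2}\mm$. An integration by parts in $t$ then yields
$$
\eta\,\Big|\int e^{-2it}Z\,dt\Big|\le C\eta\,\eps^{-5/2}\Big(1+\int\mm\,dt\Big)\le C\eta L\eps^{-3}\le C\delta\eps^{-2},
$$
because $\sqrt\eta\le\eps$. \qed

\smallskip
We now single out two cases of this identity. For $k\in\Lambda$, the flux carried by the wave $k$ is
$$
j_k:=\frac2{\sqrt\eta}\re\big(a_k^*e^{it}f_k\big),\qquad\text{so that}\quad\la E^wh\ra=\eta\sum_{k\in\Lambda}j_k .
$$
For $k\in\KK$, we define an \emph{apparent slope} $p_k(t,v)$ by
$$
N_k\,\ell_k\,p_k:=-\frac2{\sqrt\eta}\re\Big(\frac{\eps k^2}{z_k^*}\,a_k^*e^{it}f_k\Big),
$$
with $p_k=0$ if $N_k=0$. If $f_k$ were the linear response $-\sqrt\eta\,a_ke^{-it}F'/z_k$, we would have $p_k=F'$.

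Let $(\theta_k)_{k\in\KK}$ be real functions of $(t,v)$, and set $\theta_k=0$ for $k\notin\KK$. We have $z_k\ell_k=\eps k^2/z_k^*$ and $z_k(im_k)^*=1-\eps k^2/z_k^*$. So Lemma~\ref{lem:dual} gives
\begin{align}
\iint\sum_\KK\theta_kj_k&=-\iint\sum_\KK\theta_kN_k\ell_kp_k+O(\eps^{3/2})&&\text{if $(i\theta_km_k)$ is admissible},\label{eq:flux}\\
\iint\bar f\,\partial_v\sum_\KK\theta_kN_k\ell_k&=-\iint\sum_\KK\theta_kN_k\ell_kp_k+O(\eps^{3/2})&&\text{if $(\theta_k\ell_k)$ is admissible}.\label{eq:ohm}
\end{align}

The definition of $p_k$ also gives the pointwise bound $N_k\ell_kp_k^2\le\frac2\eta\eps k^2|f_k|^2$. Since $|f_{-k}|=|f_k|$, the identity $\frac12\frac d{dt}\|f\|^2=-\eps\|\partial_xf\|^2$ implies
\begin{equation}\label{eq:diss}
\frac12\|f\|^2+\iint\sum_\KK N_k\ell_kp_k^2\le\frac12\|F^\circ\|^2 .
\end{equation}

\subsection{Proof of Theorem~\ref{theo:VP}}
The existence statement is part of Lemma~\ref{lem:apriori}. For $N,I\ge0$, let
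$$
H(N,I):=\frac{(N-I)^2}{N+I},\qquad H(0,0):=0,\qquad\partial_NH(0,0):=1 .
$$
This function is homogeneous of degree one, and
\begin{equation}\label{eq:H}
\big(\sqrt N-\sqrt I\big)^2\le H\le2\big(\sqrt N-\sqrt I\big)^2,\qquad|\partial_NH|\le3,\qquad N\,(\partial_NH)^2\le9H .
\end{equation}
We define the modulated energy $\mathcal E$ and its dissipation $\DD$ by
$$
\mathcal E:=\frac12\|f-F\|^2+Y,\qquad Y:=\sum_\KK H(N_k,I_k),\qquad\DD:=\sum_\KK N_k\int\ell_k\,(p_k-F')^2\,dv .
$$
By~\eqref{eq:diss}, $\DD$ is integrable in time.

\smallskip
\noindent{\it Proof of the estimate~\eqref{eq:finalf}.}
The function $\mathcal E$ is continuous and vanishes at time $0$. We work on the largest subinterval $[0,\tau_*]$ of $[0,T]$ on which
\begin{equation}\label{eq:boot2}
\mathcal E\le\eps^{4/3},
\end{equation}
and we prove that $\mathcal E\le C\eps^{3/2}$ there.

\smallskip
\noindent{\it Step 1: the nonresonant waves.}
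Since $\bar f\ge0$ and $F$ is supported in $[0,V]$, we have $\int v^2(F-\bar f)\,dv\le C\sqrt{\mathcal E}$. By~\eqref{eq:H}, we also have $\sum_\KK|I_k-N_k|\le C\sqrt{\mathcal E}$. So~\eqref{eq:ap6} gives
\begin{equation}\label{eq:nr}
\sum_{k\notin\KK}N_k\le C\eps^{1/2}.
\end{equation}
For $k\notin\KK$ and $0<v<V$, we have $|kv-1|\ge1/2$ and $|k|\le|kv-1|/v$. Hence $\ell_k\le\eps/v^2$ and $|\partial_v\ell_k|\le2\eps/v^3$. Recall that $F$ vanishes to infinite order at $0$. It follows that the family equal to $F'/z_k^*$ for $k\notin\KK$, and to $0$ for $k\in\KK$, is admissible. Lemma~\ref{lem:dual} and~\eqref{eq:nr} give
\begin{equation}\label{eq:nrflux}
\iint F'\sum_{k\notin\KK}j_k=\iint\bar f\sum_{k\notin\KK}N_k\,\partial_v(F'\ell_k)+O(\eps^{3/2})=O(\eps^{3/2}).
\end{equation}

\smallskip
\noindent{\it Step 2: the diffusion coefficient.}
Let
$$
D_N:=\sum_\KK N_k\ell_k,\qquad\Delta:=\sum_\KK\big(\sqrt{N_k}-\sqrt{I_k}\big)^2\ell_k .
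$$
The triangle inequality gives $|\sqrt{D_N}-\sqrt{D_I}|\le\sqrt\Delta$. By~\eqref{eq:symbols} and~\eqref{eq:boot2}, we have $\Delta\le C\eps^{1/3}$ and $\int\Delta\,dv\le CY$. Using Lemma~\ref{lem:Penrose}, we deduce
\begin{equation}\label{eq:DN}
D_N\le C,\qquad\int_0^V(D_N-D)^2\,dv\le C(Y+\eps^2).
\end{equation}
We also deduce that $D_N\ge D/4$ wherever $D\ge C_1\eps^{1/3}$, for a large constant $C_1$.

On the other hand, $\ell_k\ge c\eps$ on $[0,V]$ when $2/V\le k\le3/V$. The sum of the $I_k$ over these modes is bounded from below, and so is the sum of the $N_k$, by~\eqref{eq:boot2}. So $D_N\ge c\eps$ on $[0,V]$. Combining the two lower bounds gives $D_N\ge cD^3$ on $[0,V]$. In view of~\eqref{eq:flat},
\begin{equation}\label{eq:flatN}
|\partial_\tau^i\partial_v^jF|\le C\,D_N^2\qquad(i\le1,\ j\le3).
\end{equation}

Let $\theta:=DF'/D_N$. From~\eqref{eq:symbols} and~\eqref{eq:ap3}, for $j\le2$,
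$$
|\partial_v^jD_N|\le C\eps^{-j}D_N,\qquad|\partial_v^j\partial_tD_N|\le C\eps^{-j-1/2}\sqrt{D_N}\;\mm .
$$
Together with~\eqref{eq:flatN}, this gives $|\partial_v^j\theta|\le C\eps^{-j}$ and $|\partial_v^j\partial_t\theta|\le C\eps^{-j-1/2}\mm$. By~\eqref{eq:symbols}, the families $(\theta\ell_k)_{k\in\KK}$ and $(iF'm_k)_{k\in\KK}$ are therefore admissible.

\smallskip
\noindent{\it Step 3: the particles.}
We have
$$
\frac d{d\tau}\int F\bar f\,dv=\int\bar f\,\partial_v(DF')\,dv+\int F'\sum_{k\in\Lambda}j_k\,dv+\frac1\eta\int F'\la Rh\ra\,dv .
$$
By~\eqref{eq:ap1}, \eqref{eq:ap2} and~\eqref{eq:ap4}, the integral in time of the last term is at most
$$
C\int\la|R|\ra\,L\dd\,dt\le C(\delta+\delta^2)/\eps\le C\eps^{3/2}.
$$
For the first term we use~\eqref{eq:ohm} with $\theta_k=\theta$, since $DF'=\theta D_N$. For the second term we use~\eqref{eq:nrflux}, and~\eqref{eq:flux} with $\theta_k=F'$. This gives
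$$
\int F\bar f\,dv=\|F^\circ\|^2-\iint\sum_\KK N_k\ell_k\,p_k\,(\theta+F')+O(\eps^{3/2}).
$$
Moreover, by~\eqref{eq:QL},
$$
\frac12\|F\|^2=\frac12\|F^\circ\|^2-\iint D\,F'^2=\frac12\|F^\circ\|^2-\iint\sum_\KK N_k\ell_k\,\theta F' .
$$
We expand $\|f-F\|^2$ and use these two identities together with~\eqref{eq:diss}. The result factorizes:
$$
\frac12\|f-F\|^2\le-\iint\sum_\KK N_k\ell_k\,(p_k-F')(p_k-\theta)+C\eps^{3/2}.
$$
Now $-(p_k-F')(p_k-\theta)\le-\frac12(p_k-F')^2+\frac12(F'-\theta)^2$. By~\eqref{eq:flatN} and~\eqref{eq:DN},
$$
\int D_N\,(F'-\theta)^2\,dv=\int\frac{F'^2}{D_N}\,(D_N-D)^2\,dv\le C(Y+\eps^2).
$$
We conclude that
\begin{equation}\label{eq:particles}
\frac12\|f-F\|^2\le\int_0^\tau\Big(CY-\frac12\DD\Big)d\tau'+C\eps^{3/2}.
\end{equation}

\smallskip
\noindent{\it Step 4: the waves.}
In this step $H$ and its derivatives are evaluated at $(N_k,I_k)$. By~\eqref{eq:ap5}, for $k\in\KK$,
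$$
\partial_\tau N_k=-\frac1k\int j_k\,dv+\frac4\eta\re(a_k^*r_k).
$$
Let $\theta_k:=\partial_NH/k$, which does not depend on $v$. Since $\partial_NH$ is bounded and $\int\|r\|\,dt\le C\eps^{3/2}$,
$$
Y=-\iint\sum_\KK\theta_kj_k+\int_0^\tau\sum_\KK\gamma_k^0\,I_k\,\partial_IH\,d\tau'+O(\eps^{3/2}).
$$

The map $(a,s)\mapsto\partial_NH(2|a|^2,s^2)\,a$ is homogeneous of degree one and smooth away from the origin. It is therefore Lipschitz. Also $|\partial_t\sqrt{I_k}|\le C\eta\sqrt{I_k}$. Hence $\|\partial_t(\theta_ka_k)\|\le C\mm$, and $(i\theta_km_k)_{k\in\KK}$ is admissible by~\eqref{eq:symbols}.

We apply~\eqref{eq:flux}, write $p_k=F'+(p_k-F')$, and use Euler's relation $N\partial_NH+I\partial_IH=H$. This gives
$$
Y=\int_0^\tau\sum_\KK\Big(\gamma_k^0H+N_k\,\partial_NH\,(\gamma_k^\eps-\gamma_k^0)+\frac{N_k\,\partial_NH}k\int\ell_k(p_k-F')\,dv\Big)d\tau'+O(\eps^{3/2}).
$$
The first sum is at most $CY$. The second one is at most $C\eps\sqrt Y$, by Lemma~\ref{lem:Penrose} and~\eqref{eq:H}. The third one is at most $C\sqrt{Y\DD}$, by~\eqref{eq:symbols}, \eqref{eq:H} and the Cauchy-Schwarz inequality. Therefore
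\begin{equation}\label{eq:waves}
Y\le\int_0^\tau\Big(CY+\frac12\DD\Big)d\tau'+C\eps^{3/2}.
\end{equation}

Adding~\eqref{eq:particles} and~\eqref{eq:waves}, we get $\mathcal E(\tau)\le C\int_0^\tau\mathcal E+C\eps^{3/2}$. By Gronwall's lemma, $\mathcal E\le C\eps^{3/2}$ on $[0,\tau_*]$. For small $\eps$ this strictly improves~\eqref{eq:boot2}. So $\tau_*=T$, and~\eqref{eq:finalf} follows from~\eqref{eq:H}. \qed

\smallskip
\noindent{\it Proof of the estimate~\eqref{eq:finalE}.}
For $k>0$, formula~\eqref{eq:Ew} gives
$$
\Big|\sqrt{2/\eta}\,|E_k|-\sqrt{I_k}\Big|\le\big|\sqrt{N_k}-\sqrt{I_k}\big|+\sqrt{N_{-k}}+\sqrt{2/\eta}\,|R_k| .
$$
Recall that $I_k=0$ for $k\notin\KK$. By~\eqref{eq:finalf}, \eqref{eq:nr} and~\eqref{eq:ap4}, the $\ell^2$ norm of the right side is at most $C\eps^{1/4}$. Since $\sum I_k\le C$, the Cauchy-Schwarz inequality gives~\eqref{eq:finalE}. \qed

\end{document}
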